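# Near Neighbor Search in Every Norm with Logarithmic Approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every norm on $\mathbb R^d$ and every fixed $\varepsilon>0$, we give a near neighbor data structure with approximation $O(\log d)$, space $n^{1+\varepsilon}\mathrm{poly}(d)$, query time $\mathrm{poly}(d)\log n$, and polynomial preprocessing time. This approximation was previously known only in the cell-probe model; the best time-efficient bound was $\exp(O(\sqrt{\log d\log\log d}))$. With the same resources we obtain approximation $O(\log\log d)$ for every unconditional norm and $O(\log p)$ for $\ell_p$.

## 1. Introduction

In the *$c$-approximate near neighbor problem* ($c$-ANN), we preprocess a set $P$ of $n$ points in a normed space $(\mathbb R^d,\|\cdot\|)$. For any fixed query $y$ within distance $1$ of $P$, we must return, with probability at least $2/3$, a point of $P$ within distance $c$ of $y$. Approximate *nearest* neighbor search reduces to this problem [HIM12].

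### Previous results

**General norms.** Andoni, Naor, Nikolov, Razenshteyn and Waingarten [ANNRW18a] obtained approximation $O(\varepsilon^{-2}\log d)$ with space $n^{1+\varepsilon}\mathrm{poly}(d)$ and $n^\varepsilon\mathrm{poly}(d)$ probes. Their result is in the cell-probe model, where computation is free. For fixed $\varepsilon$, the best time-efficient results are those of the same authors [ANNRW18b]:

- approximation $\exp(O(\sqrt{\log d\log\log d}))$, with query time $n^\varepsilon\mathrm{poly}(d)$ and preprocessing exponential in the dimension;
- approximation $\exp(O((\log d)^{2/3}(\log\log d)^{1/3}))$, with query time $\mathrm{poly}(d\log n)$ and polynomial space and preprocessing.

This left open whether logarithmic, or even polylogarithmic, approximation can be achieved efficiently. Kush, Nikolov and Tang [KNT21] proposed an approach through efficient average-distortion embeddings. However, Naor's embedding for general norms [Nao21] is obtained by duality and is not explicit.

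**Symmetric norms.** Indyk [Ind01] obtained approximation $O(\varepsilon^{-1}\log\log d)$ for $\ell_\infty^d$. The dependence on $d$ is optimal in restricted models [ACP08, KP12]. Andoni, Nguyen, Nikolov, Razenshteyn and Waingarten [ANNRW17] obtained $(\log\log n)^{O(1)}$ for all symmetric norms and asked whether $O(\log\log d)$ is possible.

**$\ell_p$ norms.** Andoni and Shekel Nosatzki obtained approximation $O(\varepsilon^{-1}\log p)$ with query time $n^\varepsilon\mathrm{poly}(d)$ ([AN25, Theorem 1.7], as quoted in [APSZ26]). For query time $\mathrm{poly}(d\log n)$ and polynomial space, the best bound in terms of $p$ is $p^{O(1)+\log\log p}$, due to Krauthgamer and Petruschka [KP26]. They state the conjecture that $O(\log p)$ is achievable in this regime.

### New results

Let $d\ge4$, $n\ge 2$ and $0<\varepsilon\le1/2$. Call a data structure **$\varepsilon$-efficient** if it has

- space $n^{1+\varepsilon}\,\mathrm{poly}(d/\varepsilon)$,
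- query time $\mathrm{poly}(d/\varepsilon)\log n$, and
- preprocessing time $\mathrm{poly}(nd/\varepsilon)$.

The degrees of these polynomials are absolute constants.

**Theorem 1.** *Every norm on $\mathbb R^d$ has an $\varepsilon$-efficient $O(\varepsilon^{-2}\log d)$-ANN data structure.*

This attains the cell-probe approximation with polynomial-time algorithms. It also reduces the dependence of the query cost on $n$ from $n^\varepsilon$ to $\log n$. We do not claim that $\log d$ is optimal.

A norm is *unconditional* if it is invariant under sign changes of the coordinates. Every symmetric norm is unconditional.

**Theorem 2.** *Every unconditional norm on $\mathbb R^d$ has an $\varepsilon$-efficient $O(\varepsilon^{-1}\log\log d+\varepsilon^{-3})$-ANN data structure.*

**Theorem 3.** *For every $p\ge3$, the space $\ell_p^d$ has an $\varepsilon$-efficient $O(\varepsilon^{-1}\log p+\varepsilon^{-3})$-ANN data structure.*

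For every fixed $\varepsilon$, Theorem 2 gives the approximation asked for in [ANNRW17], for a larger class of norms. Theorem 3 proves the conjecture in [KP26], with space $n^{1+\varepsilon}$ in place of $\mathrm{poly}(n)$. (For bounded $p$ the conjecture was already known; see [KP26].)

### Approach

Our starting point is the recursion that Krauthgamer, Petruschka and Petruschka [KPP26], building on [Ind01], use to construct sparse covers of $\ell_\infty^d$. Either a small ball contains half of the points and can be removed, or there is a separator whose damage is small compared with the progress it makes. Their separators are coordinate hyperplanes, which are specific to $\ell_\infty$.

We extend this dichotomy to all norms in two steps. First, we make separators soft: they reweight points instead of discarding them, and both damage and progress are measured by logarithms of weights. Second, we build separators from regularized norming functionals. A pigeonhole argument over the strength of the regularization finds a scale at which these functionals are stable and also distinguish the data. There are $O(\log d)$ scales for a Euclidean regularizer and $O(\log\log d)$ scales for an entropic one.

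### Model and notation

We use a real RAM with elementary functions and uniform random reals. The norm is given by an evaluation oracle, and each call counts as one step.

Write $|\cdot|$ for the Euclidean norm. In Theorem 1 we use coordinates in which
$$|x|\le\|x\|\le\kappa|x|,\qquad \kappa=d^{O(1)}.\tag{1}$$
Such coordinates exist by John's theorem. They depend only on the norm, and ellipsoidal rounding finds them in time polynomial in $d$ and the logarithm of any initial bound on the distortion [GLS88, Chapter 4]. For unconditional norms we instead rescale the coordinates so that $\|e_i\|=1$.

Let $B(o,r)$ be the closed ball, let $K$ be the unit ball of the dual norm, and put $D(x,y)=\max\{1,\|x-y\|\}$. We use the standard fact that the radial retraction $\mathrm{ret}_r(x)=x\min\{1,r/\|x\|\}$ is $2$-Lipschitz in every norm.

Throughout, $\mu$ is a probability measure supported on at most $n$ points, and $z,z'$ are independent samples from $\mu$. Sections 4–6 use exact solutions of convex programs. Section 7 shows that polynomial-time approximations suffice.

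## 2. Dense balls and soft separators

Call $\mu$ **$R$-spread** if $\mu(B(o,R))<1/2$ for every $o$ in its support. Put $\beta=\ln(300d)$.

A **split** on a subset $\mathcal X\supseteq\operatorname{supp}\mu$ of a normed space is a random pair $(h,\pi)$. Here $h$ maps $\mathcal X$ to a set of at most $150d$ labels, and each label $a$ has a function $\pi_a:\mathcal X\to[0,1]$. We require
$$\mathbb E\sum_a\pi_a(x)\le1\qquad\text{for all }x\in\mathcal X.\tag{2}$$
A query $y$ will go to child $h(y)$, and a data point $x$ will pass a fraction $\pi_a(x)$ of its weight to child $a$.

With $\bar\pi_a=\mathbb E_z\pi_a(z)$, define
$$\mathrm{loss}(x,y)=\mathbb E\ln\frac1{\pi_{h(y)}(x)},\qquad \mathrm{gain}(y)=\mathbb E\min\Big\{\beta,\ \ln\frac1{\bar\pi_{h(y)}}\Big\}.$$
Both are nonnegative. The split **has loss $\ell$** if $\mathrm{loss}(x,y)\le\ell D(x,y)^2$ for all $x,y\in\mathcal X$. It is **$(g,\eta)$-good on $Y$** if it has loss $\eta g$ and $\mathrm{gain}(y)\ge g$ for all $y\in Y$. We omit $Y$ when $Y=\mathcal X$.

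A split is **efficient** if it can be sampled in time $\mathrm{poly}(nd/\varepsilon)$, and then stored and evaluated in space and time $\mathrm{poly}(d/\varepsilon)$. The *trivial split* has one label and $\pi\equiv1$. Its loss and gain are zero.

**Proposition 4.** *Suppose that every $R$-spread $\mu$ has an efficient $(g,\varepsilon/40)$-good split on $\mathbb R^d$, where $g\le 1$ does not depend on $\mu$ and $1/g\le\mathrm{poly}(d/\varepsilon)$. Then there is an $\varepsilon$-efficient $(R+1)$-ANN data structure.*

*Proof.* Put $\Lambda=\ln n+\beta$, $\theta=e^{-\varepsilon\Lambda/2}$ and $S_{\max}=\lceil20\Lambda/g\rceil$.

**Construction.** We build a tree. During preprocessing each node has weights $w:P\to[0,1]$ with total $W$. At the root, $w\equiv1$. A node is a leaf if $W<\theta$ or if it has $S_{\max}$ split nodes above it. Otherwise let $\mu=w/W$. There are two cases.

- *Ball node.* If $\mu$ is not $R$-spread, store a point $o\in P$ with $\mu(B(o,R))\ge1/2$. Create one child, in which the weights in $B(o,R)$ are set to zero. A query $y$ returns $o$ if $\|y-o\|\le R+1$, and otherwise moves to the child.
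- *Split node.* If $\mu$ is $R$-spread, sample a good split with fresh randomness and store it. Child $a$ has weights $w(x)\pi_a(x)$. A query $y$ moves to child $h(y)$.

A query fails if it reaches a leaf.

**Correctness.** Fix $x\in P$ and $y$ with $\|x-y\|\le1$. Let $S\le S_{\max}$ be the number of split nodes that the query visits. At the $i$th of them, put
$$G_i=\min\{\beta,\ln(1/\bar\pi_{h(y)})\},\qquad L_i=\ln(1/\pi_{h(y)}(x)).$$
The event $S\ge i$ is determined before the $i$th split on the path is sampled. Therefore
$$\mathbb E\sum_{i\le S}G_i\ge g\,\mathbb ES,\qquad \mathbb E\sum_{i\le S}L_i\le\frac{\varepsilon g}{40}\,\mathbb ES.$$
The total weight never increases along the path. The $i$th split multiplies it by at most $e^{-G_i}$, and it is still at least $\theta$ at the last split node. So we always have
$$\sum_{i\le S}G_i\le\ln(n/\theta)+\beta\le2\Lambda.$$
It follows that $\mathbb ES\le2\Lambda/g$ and $\mathbb E\sum L_i\le\varepsilon\Lambda/20$. By Markov's inequality, with probability at least $0.8$ both $S<S_{\max}$ and $\sum L_i\le\varepsilon\Lambda/2$ hold.

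Suppose that both hold and the query reaches a leaf. At each ball node on its path, $\|y-o\|>R+1$, so $x\notin B(o,R)$. Hence the weight of $x$ at the leaf is $\exp(-\sum L_i)\ge\theta$. Then neither condition for being a leaf holds, a contradiction.

**Resources.** Each ball node at least halves the total weight. So the depth is at most $S_{\max}+\log_2(n/\theta)+1=O(\Lambda/g)$, which gives the query time.

By (2), the expected total weight at each depth is at most $n$. Every internal node has weight at least $\theta$, so the expected number of internal nodes is at most
$$(n/\theta)\cdot O(\Lambda/g)\le n^{1+\varepsilon}\mathrm{poly}(d/\varepsilon).$$
Abort the construction if the number exceeds ten times this bound. The success probability remains at least $0.7$. Each internal node takes $\mathrm{poly}(nd/\varepsilon)$ time to build and $\mathrm{poly}(d/\varepsilon)$ space, since the weights are not kept. ∎

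## 3. Basic splits

**Lemma 5 (mixing).** *Let $\mathcal X=Y_1\cup Y_2$. Suppose that for $i=1,2$ there is a split on $\mathcal X$ that is $(g_i,\eta/2)$-good on $Y_i$, with $g_i\ge2g$. Then there is a $(g,\eta)$-good split.*

*Proof.* Use split $i$ with probability $g/g_i$, and use the trivial split otherwise. ∎

**Lemma 6 (thresholds).** *Let $F:\mathcal X\to[0,1]$ be a possibly random function with $\mathbb E(F(x)-F(y))^2\le\delta^2D(x,y)^2$ for all $x,y$. There is a split with loss $3\delta$ and*
$$\mathrm{gain}(y)\ge\tfrac12\,\mathbb E|F(z)-F(y)|.$$

*Proof.* Choose $\tau$ uniformly in $[0,1]$ and set
$$h(y)=\mathbf 1[F(y)>\tau],\qquad \pi_1(x)=\frac1{1+e^{-(F(x)-\tau)/\delta}},\qquad\pi_0=1-\pi_1.$$
Then $\pi_{h(y)}(x)=1/(1+e^{-v})$ with $v=\pm(F(x)-\tau)/\delta$, and $v<0$ only if $\tau$ lies between $F(x)$ and $F(y)$. Use the bound $\ln(1+e^{-v})\le e^{-|v|}+\max\{-v,0\}$ and integrate over $\tau$. This gives
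$$\mathrm{loss}(x,y)\le2\delta+\frac{\mathbb E(F(x)-F(y))^2}{2\delta}\le3\delta D(x,y)^2.$$
If $\tau$ lies strictly between $F(z)$ and $F(y)$, then $\pi_{h(y)}(z)\le1/2$. The gain bound follows because $\min\{\beta,\ln(1/b)\}\ge1-b$ for $b\in(0,1]$. ∎

**Lemma 7 (Euclidean maps).** *Let $f$ map $\mathcal X$ to a Euclidean space, with $|f(x)-f(y)|\le\delta D(x,y)$. There is a split with loss $3\delta$ and*
$$\mathrm{gain}(y)\ge\tfrac1{24}\,\mathbb E\min\{1,|f(z)-f(y)|^2\}.$$

*Proof.* We use a random Fourier feature [RR07]. Let $F(x)=\frac12(1+\cos(\langle G,f(x)\rangle+\omega))$, where $G$ is a standard Gaussian vector and $\omega$ is uniform in $[0,2\pi]$. With $b=|f(x)-f(y)|$,
$$\mathbb E(F(x)-F(y))^2=\tfrac14\big(1-e^{-b^2/2}\big).$$
This lies between $\min\{1,b^2\}/12$ and $b^2$. Apply Lemma 6, using $|F(z)-F(y)|\ge(F(z)-F(y))^2$. ∎

From now on, $0<\eta\le 1/2$, $\gamma=10^{-7}$, and $C$ is a sufficiently large absolute constant.

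## 4. General norms

**Proposition 8.** *Assume (1). Let $J=\lceil\log_2(256\kappa^2)\rceil$ and $R=CJ/\eta^2$. Every $R$-spread $\mu$ has a $(1/R,\eta)$-good split.*

Theorem 1 follows from this and Proposition 4, with $\eta=\varepsilon/40$.

*Proof.* **Step 1: reduction to a ball.** Let $r$ be the least radius such that $\mu(B(o,r))\ge1/2$ for some $o\in\operatorname{supp}\mu$, and fix such an $o$. Since $r>R$, the map
$$T(x)=\frac R{2r}\,\mathrm{ret}_{2r}(x-o)$$
is $1$-Lipschitz. Its image lies in $B(0,R)$.

We claim that for every $m\in\mathbb R^d$, we have $\|\mathrm{ret}_{2r}(z-o)-m\|\ge r/2$ with probability at least $1/2$. If $\|m\|\ge3r/2$, the inequality holds for all $z\in B(o,r)$. If $\|m\|<3r/2$, then any $z$ that violates it has $\|\mathrm{ret}_{2r}(z-o)\|<2r$, so $z-o$ is not moved by the retraction. The violating support points therefore have pairwise distances less than $r$. By the minimality of $r$, their mass is less than $1/2$. This proves the claim.

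A good split for the image of $\mu$ under $T$ gives a good split for $\mu$ by composition with $T$. So we may assume that $\mathcal X=B(0,R)$ and
$$\mathbb E\|z-m\|\ge R/8\qquad\text{for all }m\in\mathbb R^d.\tag{3}$$

**Step 2: choosing a scale.** For $s>0$, consider the Moreau envelope of the norm [Mor65],
$$H_s(x)=\max_{u\in K}\Big(\langle u,x\rangle-\frac s2|u|^2\Big).$$
This function is convex and $1$-Lipschitz with respect to $\|\cdot\|$. The maximizer is $\Pi(x/s)$, where $\Pi$ is the Euclidean projection onto $K$. The maximizer is unique, so it is also the gradient of $H_s$.

By (1), $|u|\le\kappa$ on $K$, and
$$\|x\|-\frac{s\kappa^2}2\le H_s(x)\le\frac{|x|^2}{2s}\le\frac{\|x\|^2}{2s}.\tag{4}$$
Define $\Phi(s)=\min_m\mathbb EH_s(z-m)$. The minimum is attained, by the lower bound in (4).

Let $s_j=2^jR/(16\kappa^2)$ for $0\le j\le J$. By (3) and (4), $\Phi(s_0)\ge3R/32$. Since $s_J\ge16R$, taking $m=0$ gives $\Phi(s_J)\le R/32$. Hence some $s\in\{s_1,\dots,s_J\}$ satisfies
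$$\Phi(s/2)-\Phi(s)\ge R/(16J).$$
Fix this $s$ and a minimizer $m$ for $\Phi(s)$. Define
$$u(x)=\Pi\Big(\frac{x-m}s\Big),\qquad F(x)=H_{s/2}(x-m)-H_s(x-m),\qquad A=\mathbb EF(z).$$
The function $F$ is $2$-Lipschitz. By the choice of $s$ and the optimality of $m$,
$$A\ge R/(16J),\qquad\mathbb Eu(z)=0.\tag{5}$$

**Step 3: two inequalities.** Projections onto convex sets satisfy $|\Pi a-\Pi b|^2\le\langle\Pi a-\Pi b,a-b\rangle$. Since $u(x),u(y)\in K$, this gives
$$s|u(x)-u(y)|^2\le\langle u(x)-u(y),x-y\rangle\le2\|x-y\|.\tag{6}$$
We also claim that
$$\tfrac s4|u(x)|^2\le F(x)\le s|u(x)|^2.\tag{7}$$
Write $v=(x-m)/s$, $u=\Pi(v)$ and $u'=\Pi(2v)$. Substituting $u$ into the maximum defining $H_{s/2}$ gives the lower bound. Substituting $u'$ into the maximum defining $H_s$ gives $F(x)\le\frac s4|u'|^2$.

It remains to show $|u'|\le2|u|$. The two projections satisfy
$$\langle v-u,u'-u\rangle\le0,\qquad\langle2v-u',u-u'\rangle\le0.$$
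Twice the first inequality plus the second gives $\langle u'-2u,u'-u\rangle\le0$. By Cauchy–Schwarz, $(|u'|-2|u|)(|u'|-|u|)\le0$. This proves (7).

**Step 4: the split.** By (5), $A\ge C/(16\eta^2)$. We use one split for each of two sets of queries.

*Queries with $F(y)<A/2$.* Here $\mathbb E|F(z)-F(y)|\ge A/2$. The function $\frac12+(F-F(0))/(4R)$ maps $\mathcal X$ into $[0,1]$. Apply Lemma 6 to it with $\delta=1/(2R)$. The split has loss $3/(2R)$, and its gain on these queries is at least $A/(16R)$.

*Queries with $F(y)\ge A/2$.* Let $f=\sqrt{s/A}\;u$. By (5), (6) and (7),
$$|f(x)-f(x')|\le\sqrt{2/A}\;D(x,x'),\qquad\mathbb E|f(z)|^2\le4,\qquad|\mathbb Ef(z)|\le0.1,\qquad|f(y)|\ge0.7.$$
(The mean is zero; the slack is for Section 7.)

The variable $Z=\langle f(z),f(y)/|f(y)|\rangle$ has mean at most $0.1$ and variance at most $4$. Cantelli's inequality gives
$$\Pr[Z\le0.4]\ge0.09/4.09>1/50.$$
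On this event, $|f(z)-f(y)|\ge0.3$. Lemma 7 therefore gives a split with loss $3\sqrt{2/A}$ whose gain on these queries is at least $\gamma$.

For large $C$, both ratios of loss to gain are at most $\eta/2$, and both gains are at least $2/R$. Lemma 5 completes the proof. ∎

**Remark (an explicit average John theorem).** Naor [Nao21] proved that for every $\mu$ there is a map $f$ into Hilbert space such that $|f(x)-f(y)|^2\le\|x-y\|$ for all $x,y$, and
$$\mathbb E|f(z)-f(z')|^2\ge\mathbb E\|z-z'\|/O(\log d).$$
Steps 2 and 3 give a constructive proof for finitely supported $\mu$. Translate so that $m=0$ minimizes $\mathbb E\|z-m\|$, and call the minimum $\rho$. Then $\mathbb E\|z-z'\|\le2\rho$.

If $\mathbb E(\|z\|-4\rho)_+\ge\rho/2$, take $f(x)=\mathbf 1_{[0,\|x\|]}\in L_2(\mathbb R)$. This works because $\Pr[\|z'\|\le4\rho]\ge3/4$. Otherwise the image of $\mu$ under $\mathrm{ret}_{4\rho}$ satisfies (3) with $R=4\rho$. Then $f=\frac{\sqrt s}2\,u\circ\mathrm{ret}_{4\rho}$ works, by (5)–(7).

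## 5. Unconditional norms

Let $\Omega$ be a set of $M\le150d$ labels and let $\Delta$ be the set of probability vectors on $\Omega$. Put
$$\mathcal N=\{\nu\in\Delta:\nu_a\ge1/(2M)\text{ for all }a\},\qquad \mathrm{KL}(u\|v)=\sum_au_a\ln(u_a/v_a).$$

We need one more basic split, whose gain can be large. It uses correlated sampling by exponential clocks, in the spirit of the Poisson matching lemma [LA21].

**Lemma 9 (races).** *Let $\nu\in\mathcal N$, and let $q:\mathcal X\to\Delta$ have positive entries. Suppose that $\mathbb Eq(z)\le4\nu$ coordinatewise and that $\mathrm{KL}(q(y)\|q(x))\le\lambda D(x,y)$ for all $x,y$. There is a split with loss $2\lambda+2$ and*
$$\mathrm{gain}(y)\ge\mathrm{KL}(q(y)\|\nu)-1.$$

*Proof.* Take independent standard exponential variables $X_a$, and set
$$h(y)=\arg\min_aX_a/q_a(y),\qquad\pi_a(x)=(1+X_a/q_a(x))^{-2}.$$
Condition (2) holds because $\mathbb E\pi_a(x)\le\int_0^\infty(1+v/q_a(x))^{-2}dv=q_a(x)$.

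The label $h(y)$ has law $q(y)$. The minimum $X_*=\min_aX_a/q_a(y)$ is a standard exponential variable independent of $h(y)$. Applying Jensen's inequality first to $X_*$ and then to the label gives
$$\begin{aligned}\mathrm{loss}(x,y)&\le2\sum_aq_a(y)\ln\Big(1+\frac{q_a(y)}{q_a(x)}\Big)\\&=2\,\mathrm{KL}(q(y)\|q(x))+2\sum_aq_a(y)\ln\Big(1+\frac{q_a(x)}{q_a(y)}\Big)\\&\le2\lambda D(x,y)+2\ln2.\end{aligned}$$

Since $(1+v)^2\ge4v$, we have $\bar\pi_a\le\mathbb E_zq_a(z)/(4X_a)\le\nu_a/X_a$. Also $\ln(q_a(y)/\nu_a)\le\ln(2M)\le\beta$. So for $a=h(y)$,
$$\min\{\beta,\ln(1/\bar\pi_a)\}\ge\ln(q_a(y)/\nu_a)+\ln\min\{X_*,1\}.$$
Take expectations and use $\mathbb E\ln\min\{X_*,1\}\ge\int_0^1\ln v\,dv=-1$. ∎

**Proposition 10.** *Consider an unconditional norm on $\mathbb R^k$ with $k\le64d$. Let $M=2k+1$ and $R=C(\eta^{-1}\ln\ln(2M)+\eta^{-3})$. If*
$$\Pr[\|z-z'\|\ge R]\ge1/16,\tag{8}$$
*then $\mu$ has a $(1/R,\eta)$-good split.*

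Every $R$-spread measure satisfies (8). So Theorem 2 follows from this and Proposition 4.

*Proof.* **Step 1: a payoff function.** Translate so that $0$ is a median of every coordinate of $z$. Let $\Omega$ consist of the signed coordinates $a=(i,\sigma)\in[k]\times\{\pm1\}$ and one dummy label. For $a=(i,\sigma)$ put $x_a=\min\{R,(\sigma x_i)_+\}$. Let $K_+=K\cap\mathbb R_{\ge0}^k$. For $u\in\Delta$ define
$$Q(x,u)=\max_{\varphi\in K_+}\sum_{a=(i,\sigma)}\Big(\min\{Ru_a,\ \varphi_ix_a\}-\frac R2u_a\Big).$$
This function has four properties.

(a) *$Q$ is concave in $u$, is $(R/2)$-Lipschitz in $u$ for the $\ell_1$ norm, and satisfies $|Q|\le R/2$.* The sum is jointly concave in $(u,\varphi)$. Each summand vanishes at $u_a=0$ and has slopes $\pm R/2$ in $u_a$.

(b) *$Q$ is $1$-Lipschitz in $x$.* For $\varphi\in K_+$, unconditionality gives
$$\sum_a\varphi_i|x_a-y_a|\le\sum_i\varphi_i|x_i-y_i|\le\|x-y\|.$$

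(c) *For every fixed $u$, $\mathbb EQ(z,u)\le0$.* We have $Q(z,u)\le\sum_aRu_a(\mathbf 1[z_a>0]-\frac12)$, and $\Pr[z_a>0]\le1/2$.

(d) *$\mathbb E\max_uQ(z,u)\ge R/128$.* The dummy label shows that the maximum is always nonnegative. Suppose $\|x\|\ge R/2$. Since $\|e_i\|=1$, the vector $(\min\{R,|x_i|\})_i$ also has norm at least $R/2$. So some $\varphi\in K_+$ satisfies $\sum_a\varphi_ix_a=R/2$. Take $u_a=\varphi_ix_a/R$ and put mass $1/2$ on the dummy label. Then $Q(x,u)\ge R/4$. Finally, (8) implies $\Pr[\|z\|\ge R/2]\ge1/32$.

**Step 2: entropic regularization.** For $t>0$ and $\nu\in\mathcal N$, let
$$V_{t,\nu}(x)=\max_{u\in\Delta}\big(Q(x,u)-t\,\mathrm{KL}(u\|\nu)\big).$$
This function is $1$-Lipschitz in $x$, nonincreasing in $t$, and bounded by $R/2$ in absolute value. Let $u(x)$ be the unique maximizer. It has full support, because entropy has infinite slope at the boundary of $\Delta$ and $Q$ is Lipschitz.

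We claim that
$$\mathrm{KL}(u(y)\|u(x))\le2\|x-y\|/t.\tag{9}$$
This is the usual three-point argument. The function
$$v\mapsto Q(x,v)-t\,\mathrm{KL}(v\|\nu)+t\,\mathrm{KL}(v\|u(x))$$
is concave, since the difference of the two divergences is linear in $v$. At $v=u(x)$ the last term has derivative zero along $\Delta$, so all directional derivatives of the function are nonpositive there. Hence its maximum is $V_{t,\nu}(x)$. Evaluating it at $v=u(y)$ gives
$$t\,\mathrm{KL}(u(y)\|u(x))\le V_{t,\nu}(x)-V_{t,\nu}(y)+Q(y,u(y))-Q(x,u(y))\le2\|x-y\|.$$

Next we optimize $\nu$, as in rate–distortion theory [Bla72]. Put
$$\Psi(t)=\max_{\nu\in\mathcal N}\mathbb EV_{t,\nu}(z).$$
This is a concave maximization, by the joint convexity of $\mathrm{KL}$.

Let $\nu$ be optimal and let $\bar u=\mathbb Eu(z)$. Keeping each $u(z)$ fixed shows that for every $\nu'\in\mathcal N$,
$$\mathbb EV_{t,\nu'}(z)\ge\mathbb EV_{t,\nu}(z)+t\sum_b\bar u_b\ln(\nu'_b/\nu_b).\tag{10}$$
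So $\nu$ maximizes $\sum_b\bar u_b\ln\nu'_b$ over $\nu'\in\mathcal N$. The first-order condition is $\sum_b\bar u_b\nu'_b/\nu_b\le1$ for all $\nu'\in\mathcal N$. For each label $a$ there is a $\nu'\in\mathcal N$ with $\nu'_a\ge1/2$. Hence $\bar u\le2\nu$. We will use only
$$\mathbb Eu(z)\le3\nu.\tag{11}$$

**Step 3: choosing a scale.** Let $C_1$ be a large absolute constant, chosen before $C$. Put $t_j=2^j/\ln(2M)$, and let $J$ be the first index with $t_J\ge C_1/\eta^2$. Since $\mathrm{KL}(u\|\nu)\le\ln(2M)$ for $\nu\in\mathcal N$, property (d) gives $\Psi(t_0)\ge R/128-1$.

**Case I: some $t=t_j$ with $j<J$ satisfies $\Psi(t)-\Psi(2t)\ge C_1(1+t)/\eta$.**

Take $\nu$ optimal for this $t$. Put $F=V_{t,\nu}-V_{2t,\nu}$ and $A=\mathbb EF(z)$. Then $F$ is $2$-Lipschitz with values in $[0,R]$, and
$$A\ge\Psi(t)-\Psi(2t)\ge C_1(1+t)/\eta.$$

For queries with $F(y)<A/2$, apply Lemma 6 to $F/R$. This gives loss $6/R$ and gain at least $A/(4R)$.

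Now consider queries with $F(y)\ge A/2$. Substituting $u(y)$ into the maximum defining $V_{2t,\nu}(y)$ shows that $t\,\mathrm{KL}(u(y)\|\nu)\ge F(y)\ge A/2$.

Let $q=(u+\nu)/2$. By (11), $\mathbb Eq(z)\le2\nu$. By (9) and joint convexity, Lemma 9 applies with $\lambda=1/t$. The inequalities $q\ge u/2$ and $q\ge\nu/2$ give
$$\mathrm{KL}(q(y)\|\nu)\ge\tfrac12\mathrm{KL}(u(y)\|\nu)-\ln2.$$
So the split has loss $2(1+t)/t$, and its gain on these queries is at least $A/(4t)-2\ge A/(8t)$.

The two ratios of loss to gain are at most $24/A$ and $16(1+t)/A$. For large $C_1$, both are at most $\eta/2$ and both gains are at least $2/R$. Apply Lemma 5.

**Case II: there is no such $j$.**

We have $t_J<2C_1/\eta^2$ and $J=O(\ln\ln(2M)+\ln(C_1/\eta))$. So for large $C$,
$$\Psi(t_J)\ge\frac R{128}-1-\frac{C_1}\eta(J+t_J)\ge\frac R{256}.$$
Take $t=t_J$ and an optimal $\nu$. Then $\mathbb EQ(z,u(z))\ge R/256$. By (c), $\mathbb EQ(z,u(y))\le0$ for every $y$. So (a) gives
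$$\mathbb E\|u(z)-u(y)\|_1\ge1/128\qquad\text{for every }y.$$

Let $f(x)=(\sqrt{u_a(x)})_{a\in\Omega}$. The standard inequalities for the Hellinger distance give
$$\tfrac14\|u(x)-u(y)\|_1^2\le|f(x)-f(y)|^2\le\mathrm{KL}(u(y)\|u(x)).$$
The left side is at most $1$, so $\mathbb E\min\{1,|f(z)-f(y)|^2\}\ge256^{-2}$. By (9), Lemma 7 applies with $\delta=\sqrt{2/t}$. It gives gain at least $\gamma$ everywhere, and loss $3\sqrt{2/t}\le\eta\gamma/2$ for large $C_1$. Use this split with probability $1/(\gamma R)$ and the trivial split otherwise. ∎

## 6. The spaces $\ell_p$

We prove Theorem 3. If $2^p>d$, it follows from Theorem 2. So assume $2^p\le d$.

We map $\ell_p^d$ randomly into $\ell_\infty^k$, where $k=\lceil64\cdot2^p\rceil\le64d$. The map uses max-stable scaling [And09], together with the observation of [BBM+24] that only $2^{O(p)}$ scaled coordinates are large.

Let $\eta'=\varepsilon/(40\cdot192)$. Let $R=O(\varepsilon^{-1}\log p+\varepsilon^{-3})$ be the radius in Proposition 10 for $\ell_\infty^k$ and $\eta'$. By Proposition 4, it suffices to give a $(1/(16R),192\eta')$-good split for every $4R$-spread $\mu$ on $\ell_p^d$.

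Translate so that $0$ is a median of every coordinate. Since $\mu$ is $4R$-spread, $\Pr[\|z\|_p>2R]\ge1/2$. Write $\hat x=\mathrm{ret}_{2R}(x)$.

Let $\xi_i=X_i^{-1/p}$, where the $X_i$ are independent standard exponential variables. Independently, let $\iota:[d]\times\{\pm1\}\to[k]$ be a uniformly random function. Define $\chi:\mathbb R^d\to\mathbb R^k$ by
$$\chi_b(x)=\max\big(\{R\}\cup\{\sigma\xi_i\hat x_i:\iota(i,\sigma)=b\}\big).$$

**Expansion.** For every vector $v$, the variable $\max_i\xi_i|v_i|$ has the same law as $\|v\|_pX_1^{-1/p}$. Also $\mathbb EX_1^{-2/p}=\Gamma(1-2/p)\le\Gamma(1/3)<2.7$. Since the retraction is $2$-Lipschitz,
$$\mathbb E\max\{1,\|\chi(x)-\chi(y)\|_\infty\}^2\le1+11\|x-y\|_p^2\le12D(x,y)^2.\tag{12}$$

**Spread.** Let $(i,\sigma)$ maximize $\sigma\xi_i\hat z_i$. The maximum is at least $2R$ with probability at least $(1-1/e)/2$. Given $z$ and $\xi$, we have $\sigma z'_i\le0$ with probability at least $1/2$.

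The expected number of pairs $(j,\sigma')$ with $\sigma'\xi_j\hat z'_j>R$ is at most $\mathbb E\|\hat z'\|_p^p/R^p\le2^p$. So the probability that such a pair, other than $(i,\sigma)$, is mapped to $b=\iota(i,\sigma)$ is at most $2^p/k\le1/64$.

Hence $\chi_b(z)\ge2R$ and $\chi_b(z')=R$ with probability at least $(1-1/e)/4-1/64>1/8$. It follows that, with probability at least $1/16$ over $\chi$, the image of $\mu$ satisfies (8).

**The split.** Sample $\chi$ once and test (8) for the image of $\mu$. If it holds, use the split of Proposition 10 composed with $\chi$. Otherwise use the trivial split. The gain is at least $1/(16R)$ for every query, and by (12) the split has loss $12\eta'/R$. ∎

## 7. Efficiency of the splits

Put $N=d/\varepsilon$. Each split above is described by $\mathrm{poly}(N)$ numbers: translations, scales, the vector $m$ or $\nu$, and the random choices. Evaluating it does not require the dataset. Apart from the convex programs, all steps are elementary. It remains to show that these programs can be solved accurately enough in polynomial time.

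We use the standard guarantee of the ellipsoid method [GLS88, Chapter 4]. Suppose that a convex body has a weak membership oracle and known inner and outer balls. Then a bounded convex function on it, which can be evaluated to any precision, can be minimized deterministically to additive error $\zeta$. The number of steps is polynomial in the dimension and in the logarithms of $1/\zeta$, the ratio of the radii, and the bound on the function.

Applying this to the unit ball evaluates the dual norm. That gives weak membership oracles for $K$ and $K_+$.

All parameters are polynomially bounded:

- In Section 4, the inputs lie in $B(0,R)$, and $R,\kappa,s,1/s,A\le\mathrm{poly}(N)$. By (4), a minimizer $m$ satisfies $\|m\|\le2R+s\kappa^2/2$.
- In Section 5, $x_a\in[0,R]$ and $R,t,1/t,1/\nu_a\le\mathrm{poly}(N)$. Moreover $\operatorname{conv}(0,e_1,\dots,e_k)\subseteq K_+\subseteq[0,1]^k$.

Take $\zeta=N^{-C_2}$ for a large absolute constant $C_2$. The programs for $H_s(x)$ and $V_{t,\nu}(x)$ can then be solved to error $\zeta$ in time $\mathrm{poly}(N)$. The programs for $\Phi(s)$ and $\Psi(t)$ are needed only in preprocessing, and take time $\mathrm{poly}(nN)$. The errors have three effects.

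1. **Choice of scale.** The pigeonhole inequalities and the lower bounds on $A$ change by $O(J\zeta)$, which is negligible.

2. **Choice of $m$ and $\nu$.** The objective defining $\Phi(s)$ has a $(1/s)$-Lipschitz gradient. So a $\zeta$-optimal $m$ satisfies $|\mathbb Eu(z)|^2\le2\zeta/s$, which gives $|\mathbb Ef(z)|\le0.1$.

   By (10), a $\zeta$-optimal $\nu$ maximizes $\sum_b\bar u_b\ln\nu'_b$ over $\mathcal N$ to within $\zeta/t$. The Hessian of this function has norm at most $4M^2$ on $\mathcal N$. For small $\zeta$, it follows that $\sum_b\bar u_b\nu'_b/\nu_b\le3/2$ for all $\nu'\in\mathcal N$, which gives (11). The splits were analyzed using only these weaker bounds.

3. **Evaluation.** Fix the stored parameters. The objectives defining $u(x)$ are strongly concave with modulus $s$ or $t$. A deterministic solver therefore computes fixed functions that approximate $F$, $f$ and $q$ uniformly, within any desired inverse polynomial in $N$. We keep their values in the required ranges and apply Lemmas 6, 7 and 9 to these computed functions.

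   Recall that $D\ge1$, that $\delta,\lambda\ge1/\mathrm{poly}(N)$, and that $q_a\ge1/(4M)$. So the errors at most double $\delta$ and $\lambda$, and they preserve $\mathbb Eq(z)\le4\nu$. Every gain bound obtained from these lemmas is at least $2/R$, so it is at most halved.

These constant factors are absorbed by increasing $C_1$ and $C$. Thus all the splits are efficient, which completes the proofs of Theorems 1–3. ∎
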